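\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\len}{\operatorname{len}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Non-uniformly hyperbolic horseshoes of arbitrary dimension]{Conservative horseshoes of arbitrary dimension typically bifurcate into non-uniformly hyperbolic horseshoes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the restriction on Hausdorff dimension in the work of Palis and Yoccoz on first heteroclinic bifurcations can be dropped for typical area-preserving families. Whatever the dimension of the initial horseshoe, the following holds after a random $C^r$-small perturbation of the family, for a set of parameters of density one at the bifurcation: all invariant measures of the maximal invariant set are hyperbolic, there are no elliptic points, and the stable and unstable sets have nearly the expected dimension.
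\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A first tangency of a horseshoe of dimension less than one is followed, for most parameters, by uniformly hyperbolic dynamics \cite{PT}. In 2009, Palis and Yoccoz \cite{PY} went beyond this threshold: for slightly thicker horseshoes, most parameters produce \emph{non-uniformly hyperbolic horseshoes}. For area-preserving maps, their hypothesis says that the dimension is below $6/5$. Matheus and Palis \cite{MP} then proved that the stable sets of these objects have dimension less than two. Matheus, Palis and Yoccoz \cite{MPY} obtained the expected value when the initial dimension is below $22/21$.

Palis and Yoccoz expected their picture to persist for all dimensions less than two. The obstacle is that the tangencies of a thick horseshoe return to the critical region and combine into tangencies of higher order. The purpose of this article is to remove the restriction on the dimension for typical area-preserving families.

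\subsection{Conservative heteroclinic bifurcations}
Let $(g_t)_{|t|\le t_0}$ be a $C^\infty$ family of area-preserving diffeomorphisms of a compact surface $M$. We suppose that $g_0$ has a horseshoe $K$ containing periodic points $p_s,p_u$ with different orbits. We also suppose that $W^s(p_s)$ and $W^u(p_u)$ have a quadratic tangency at $q\notin K$ which unfolds with non-zero speed. The tangency is a \emph{first} one: $K\cup\mathcal O(q)$ has a compact neighborhood $W$ in which it is the maximal invariant set of $g_0$. For $f$ close to $g_0$ we put
$$\Lambda_f=\bigcap_{n\in\mathbb Z}f^{-n}(W).$$
Since area is preserved, $W^s(K)$ and $W^u(K)$ have the same transverse dimension $d^0\in(0,1)$. The hypotheses of \cite{PY} and \cite{MPY} read $d^0<3/5$ and $d^0<11/21$. We make no assumption on $d^0$.

\subsection{Statement of the main theorem}

\begin{theorem}\label{t.A}
Let $r\ge2$ be an integer and $\delta>0$. There are a countable product of squares $\Omega$, with its product probability, and for each $\xi\in\Omega$ a $C^r$ family $(f^\xi_t)$ of area-preserving diffeomorphisms. Each of these families is $\delta$-close to $(g_t)$ in the $C^r$ topology and generically unfolds a first tangency at $q$. There are $\kappa,c>0$ such that, for almost every $\xi$ and all small $\varepsilon$, the map $f=f_t^\xi$ has the following properties for all $t\in(0,\varepsilon)$ outside a set of measure $\varepsilon^{1+c}$.
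\begin{itemize}
\item[(a)] Every ergodic measure on $\Lambda_f$ has Lyapunov exponents $\pm\chi$ with $\chi\ge\kappa$. In particular, all periodic points in $\Lambda_f$ are hyperbolic.
\item[(b)] The Hausdorff dimensions of $W^s(\Lambda_f)$ and $W^u(\Lambda_f)$ are less than $2$, and differ from $1+d^0$ by at most $\delta$.
\end{itemize}
\end{theorem}

\begin{remark}
The perturbations are written down in \S\ref{ss.family}. The theorem shows in particular that families with properties (a) and (b) for most parameters are $C^r$-dense among conservative first heteroclinic bifurcations. Some parameters must be excluded, because the unfolding of a tangency creates elliptic islands \cite{D}.
\end{remark}

\begin{remark}
Inside the range of \cite{PY} and \cite{MPY}, those papers give more. They treat every smooth family, conservative or not, they describe the geometry of $\Lambda_f$, and \cite{MPY} gives an exact formula for the dimension. Our theorem concerns almost every $C^r$ perturbation of a conservative family, and non-uniform hyperbolicity is meant in the sense of (a). The dissipative case is not settled here.
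\end{remark}

\begin{remark}
Random perturbations attached to words of a horseshoe were used by Moreira and Yoccoz \cite{MY}. The difficulty caused by recurrent orbits is familiar from Kaloshin--Hunt \cite{KH} and from Gorodetski--Kaloshin \cite{GK}, who bound the number of returns in their study of sinks near a homoclinic tangency. We impose no such bound. The idea of ordering repeated pieces by multiplicity comes from the theory of random groups, where Ollivier \cite{O} uses it to prove Gromov's density theorem. The tree-like geometry of products of matrices is also exploited in the recent work \cite{OA} on the standard map.
\end{remark}

\subsection{Outline of the proof of the main result}
The derivatives along an orbit trace a path in the hyperbolic plane. On a large scale this path is a walk on a tree, and expansion is lost when the walk retraces its steps. Each unit of lost expansion imposes a linear condition on the perturbation, and so costs one unit of logarithmic probability. Each unit of the walk supplies only $\theta<1$ units of entropy, where $\theta$ is slightly larger than $d^0$. If different parts of an orbit were perturbed independently, a first moment estimate would finish the proof.

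The difficulty is that an orbit may repeat the same word many times. The conditions may then coincide, or the effects of a perturbation at different visits may cancel. Our main tool, Proposition \ref{p.peel}, is a procedure that removes the conditions one at a time, using the least repeated words first. It rests on a dichotomy: a word at which cancellation is possible lies in a smaller retraced part of the walk, and that part pays for its entropy. The result is an inequality with the same constant as in the independent case. It can therefore be propagated through all scales. Tangencies of higher order are never classified, because Yomdin's theorems turn the linear conditions into bounds on measure.

\subsection{Organization of the paper}
In Section \ref{s.prelim} we construct the perturbations and reduce Theorem \ref{t.A} to a counting estimate. Section \ref{s.excl} defines the good parameters. Section \ref{s.trees} is purely combinatorial. The counting estimate is proved in Section \ref{s.ind}.

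\section{Preliminaries}\label{s.prelim}

Fix $\theta$ with $d^0<\theta<\min(1,d^0+\delta)$. We consider $t\in[\varepsilon,2\varepsilon]$ with $\varepsilon$ small, and we write $\lambda=\log(1/\varepsilon)$. Integer parts are omitted.

\subsection{Coding of orbits}
As in \cite[\S2.2]{MPY}, choose a Markov partition by disjoint rectangles with $K$ in their interior, such that the orbit of $q$ lies outside them during a single interval of time containing $0$. Add small disjoint disks around the points of the orbit in this interval. We obtain compact \emph{pieces} $U_a\subset\operatorname{int}W$, $a\in\mathcal A$, each inside an area-preserving chart. Norms, derivatives and translations refer to these charts. For $f$ close to $g_0$, the set $\Lambda_f$ lies in $U=\bigcup U_a$, at a definite distance from $\partial U$. Put $C_1=\log\#\mathcal A$.

A visit to the disk around $q$ is a \emph{pass}. A factor of the itinerary of $q$ is a \emph{$q$-word}; there are $O(n)$ of them of length $n$. Let $n_u,n_s$ be the times in which the orbits of $p_u,p_s$ expand by $e^{0.97\lambda}$. A sequence of symbols is \emph{admissible} if each pass is preceded by $n_u$, and followed by $n_s$, symbols of the itinerary of $q$. These two stretches are the \emph{sojourns} of the pass. From now on, a \emph{word} is a factor $w=w_0\dots w_n$ of an admissible sequence, and $|w|=n$. Two sojourns overlap only for a bounded time, and $w$ has $O(1+n/\lambda)$ passes.

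\subsection{The random family}\label{ss.family}
Let $\ell_0$ be large. For $\ell\ge\ell_0$ and $v\in\mathcal A^{[-\ell,\ell]}$, let the $\xi_v$ be independent and uniform in $[-1,1]^2$, except that $\xi_v=0$ if $v$ is a $q$-word. This defines $\Omega$.

Put $f_{t,\ell_0}=g_t$. Given $f_{t,\ell}$, let $E_v$ be the set of $(t,z)$ such that $f_{t,\ell}^j(z)\in U_{v_j}$ for $|j|\le\ell$. There is $\Gamma\geq1$, depending only on $(g_t)$ and the pieces, such that for all $C^1$-close families the number $e^\Gamma$ bounds the derivatives of the maps and their inverses, and the sets $E_v$ are $e^{-\Gamma\ell}$-separated. Choose smooth functions $\psi_v$ with disjoint supports, equal to $1$ on the $\frac1{10}e^{-\Gamma\ell}$-neighborhood of $E_v$, with $k$-th derivatives $O(e^{k\Gamma\ell})$. Let
$$\sigma_\ell=e^{-20r\Gamma\ell},$$
and let $\Psi_{t,\ell}$ be the time-one map of the Hamiltonian $\sigma_\ell\sum_v\psi_v(t,z)\,(\xi_v\wedge z)$. The sign is chosen so that $\Psi_{t,\ell}$ is the translation by $\sigma_\ell\xi_v$ near $E_v$. Set
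$$f_{t,\ell+1}=\Psi_{t,\ell}\circ f_{t,\ell},\qquad f_t=f_t^\xi=\lim_{\ell\to\infty}f_{t,\ell}.$$
The limit is a $C^r$ family, as close to $(g_t)$ as we wish if $\ell_0$ is large. Each $\Psi_{0,\ell}$ is the identity near the orbits of $q,p_s,p_u$. Hence $(f_t)$ generically unfolds a quadratic tangency at $q$.

The orbits of $\Lambda_{f_t}$ leave the rectangles only through the lenticular region bounded by the continuations of $W^u(p_u)$ and $W^s(p_s)$; see \cite{PY} and \cite[\S2.2]{MPY}. The reason is that the branches of $W^u(p_s)$ and $W^s(p_u)$ on the side not accumulated by $K$ leave $U$. This region reduces to $q$ for $t=0$ and has width $O(\varepsilon)$ for $t\in[\varepsilon,2\varepsilon]$. Therefore all itineraries in $\Lambda_{f_t}$ are admissible when $\varepsilon$ is small, uniformly in $\xi$.

\subsection{Orbits of words}
Let $w$ be a word of length $n$ and put $\partial(j)=\min(j,n-j)$. An \emph{orbit of $w$} is a sequence $z_j\in U_{w_j}$ such that
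\begin{equation}\label{e.orbit}
\Big|z_j-g_t(z_{j-1})-\sum_{\ell_0\le\ell\le\partial(j)}\sigma_\ell\,\xi_{w[j-\ell,j+\ell]}\Big|\le\sum_{\ell\ge\ell_0,\ \ell>\partial(j)}\sigma_\ell^{1/2}.
\end{equation}
An \emph{exact orbit} is a sequence for which the left side vanishes, with $z_j$ only required to lie in a fixed small neighborhood of $U_{w_j}$. The restriction of an orbit is an orbit of the corresponding factor. The orbits of $w$ depend only on $t$ and on the $\xi_v$ such that $v$ is a factor of $w$.

Let $A_{ij}\in SL(2,\mathbb R)$ be the product of the matrices $Dg_t(z_k)$ from time $i$ to time $j$, with $A_{ji}=A_{ij}^{-1}$, and put
$$d(i,j)=\log\|A_{ij}\|.$$
Thus $2d(i,j)$ is the distance between two points of a path in the hyperbolic plane. In particular, $d$ satisfies the four-point inequality of a tree up to an additive constant.

\begin{lemma}\label{l.exact}
For every orbit of $w$ there is an exact orbit whose function $d$ differs by a bounded amount. Every forward orbit of $f_t$ converging to $\Lambda_{f_t}$ consists, from some time on, of orbits of words, and using $Df_t$ in place of $Dg_t$ changes $d$ by a bounded amount.
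\end{lemma}

\begin{proof}
Write $\partial'=\max(\partial,\ell_0)$. The right side of \eqref{e.orbit} is $O(e^{-10\Gamma\partial'(j)})$. So the exact solution through $z_{n/2}$ differs from $z_j$ by $O(e^{-8\Gamma\partial'(j)})$, and so do the one-step matrices. Conjugating the difference at time $k$ to a time $j$ between $k$ and the nearest end costs at most $e^{2\Gamma\partial(k)}$. Hence the two products from $n/2$ to $j$ differ by a left factor close to the identity. This proves the first claim.

An orbit of $f_t$ close to $\Lambda_{f_t}$ has an admissible itinerary and stays away from $\partial U$. For $\ell\le\partial(j)$, the $f_{t,\ell}$-orbit of $f_{t,\ell}(z_{j-1})$ stays $O(\sigma_\ell e^{2\Gamma\ell})$-close to it during $\ell$ steps in both directions. So $\Psi_{t,\ell}$ acts there as the translation in \eqref{e.orbit}. For larger $\ell$, the map $\Psi_{t,\ell}$ is $\sigma_\ell^{1/2}$-close to the identity in $C^1$. The same comparison of products applies.
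\end{proof}

For $\ell_0$ large and $\varepsilon$ small, the hyperbolicity of $K$ gives the following standard facts, for orbits and exact orbits. The constants $c_1$ and $\kappa$ depend only on $g_0$ and $\theta$.
\begin{itemize}
\item[(H1)] If $i<j<k$ and there is no pass strictly between $i$ and $k$, then $d(i,k)\ge c_1(k-i)-C$ and $d(i,j)+d(j,k)\le d(i,k)+C$. The $d$-length of a complete sojourn lies between $0.95\lambda$ and $\lambda$.
\item[(H2)] Orbits of the same word are close except near the passes and the ends. Thus, given $\rho>0$, they follow at most $C(\rho)^{1+n/\lambda}$ sequences of $\rho$-balls. For $\varepsilon$ small in terms of $\rho$, this remains true if $t\in[\varepsilon,2\varepsilon]$ and the $\xi_v$ with $|v|\ge C(\rho)$ are allowed to vary.
\item[(H3)] By Bowen's formula, $\sum_w\sup e^{-\theta d(0,n)}\le Ce^{-2\kappa n}$, where $w$ runs over the words of length $n$ which stay in the rectangles.
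\end{itemize}
Decreasing $\kappa$, we fix $\beta>0$ such that
\begin{equation}\label{e.const}
\theta+2\beta\le1,\qquad\theta-\kappa/c_1\ge0.8\,(\theta+2\beta).
\end{equation}

\subsection{The counting estimate}
For an orbit and an interval $[a,b]$, put
$$R(a,b)=\tfrac12\log\det\sum_{j=a}^bA_{aj}^TA_{aj}=\max_{a\le i,j\le b}d(i,j)+O(\log(b-a+2)).$$
The second equality holds because the determinant equals $b-a+1+\sum_{i<j}\|A_{ij}\|_{HS}^2$. Define
$$e(w)=\theta\inf R(0,|w|)-\kappa|w|,\qquad Z_n=\sum_{|w|=n}e^{-e(w)},$$
where the infimum is over the orbits of $w$.

\begin{theorem}\label{t.B}
There are $n_*$ and $c'>0$ such that, for $\varepsilon$ small, we have $Z_n\le1$ for all $n\ge n_*$, outside a subset of $[\varepsilon,2\varepsilon]\times\Omega$ of normalized measure $\varepsilon^{c'}$.
\end{theorem}

We shall use two theorems of Yomdin.
\begin{itemize}
\item[(Y1)] (\cite{Y87}, \cite{G}, and \cite{Bu} for sequences of maps.) Let $F_1,F_2,\dots$ be local maps of $\mathbb R^D$, uniformly bounded in $C^k$ and $e^\Gamma$-Lipschitz, and let $\alpha>0$. There are $\rho,C>0$ such that the points whose orbit follows $n$ given $\rho$-balls are covered by $Ce^{(D\Gamma/k+\alpha)n}$ charts $\psi:[0,1]^D\to\mathbb R^D$ with the following property: the derivatives of orders $1,\dots,k$ of all the maps $F_j\circ\dots\circ F_1\circ\psi$, $0\le j\le n$, are bounded by $1$.
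\item[(Y2)] (\cite{Y83}, \cite[Ch.~9]{YC}.) Let $\pi:[0,1]^D\to\mathbb R^m$ have derivatives of orders $1,\dots,k$ bounded by $1$, and let $\rho<1$. The image of the set where the singular values of $D\pi$ are at most $\varsigma_1\ge\dots\ge\varsigma_m$ is covered by $C\rho^{-D/k}\prod_i\max(1,\varsigma_i/\rho)$ balls of radius $\rho$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t.A} from Theorem \ref{t.B}]
Since $\kappa$ and $\Gamma$ do not depend on $r$, we may assume that $r$ is large. Apply Markov's inequality and the Borel--Cantelli lemma to dyadic values of $\varepsilon$. It then suffices to prove (a) and (b) when $Z_n\le1$ for all $n\ge n_*$.

In this case $\theta R(0,n)\ge\kappa n$ along every orbit in $\Lambda_f$. For a typical point of an ergodic measure, $R(0,n)=\chi n+o(n)$. This gives (a).

For (b), consider the points whose forward orbit stays close to $\Lambda_f$ and starts with a word $w$ of length $n$. By (H2) and (Y1), they are covered by $Ce^{\kappa n/4}$ charts. At such a point, the derivative of the chart maps the unit ball into $\{v:\sum_{j\le n}|Df^jv|^2\le n+1\}$. Its singular values therefore satisfy
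$$\varsigma_1\varsigma_2\le\mathsf a:=Cn\,e^{-\inf R(0,n)}.$$
Sort the points according to the dyadic size of $\varsigma=\max(\varsigma_1,\mathsf a^{1/2})\le1$, and apply (Y2) with $\rho=\mathsf a/\varsigma\le\mathsf a^{1/2}$. Each class in each chart contributes at most $C\rho^{-2/r}\varsigma^{1-\theta}\mathsf a^\theta\le e^{Cn/r}\mathsf a^\theta$ to the sum of the $(1+\theta)$-th powers of the radii. The total is at most $e^{-\kappa n/2}Z_n$ for $n$ large. Hence $HD(W^s(\Lambda_f))\le1+\theta$. The same argument with time reversed applies to $W^u(\Lambda_f)$. The lower bounds hold because $\Lambda_f$ contains the continuation of $K$, whose dimensions vary continuously \cite{MM}.
\end{proof}

\section{Exclusion of parameters}\label{s.excl}

Fix $\epsilon_0\le1/\Gamma$ such that $\epsilon_0\lambda<\frac12\min(n_u,n_s)$.

\subsection{Schemes}
A \emph{scheme} of size $n$ and degree $Q$ consists of:
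\begin{itemize}
\item at most $Q$ disjoint intervals of $[0,n]$;
\item integers $\ell\in[\sqrt n,n/Q^3]$ and $J,\gamma\in[0,Qn]$;
\item at most $Q$ times in the intervals, at distance at least $\ell$ from their ends, partitioned into classes called \emph{handles};
\item at most $Q$ disjoint subintervals, called \emph{tiles}, partitioned into classes.
\end{itemize}
For fixed $Q$, the number of schemes is polynomial in $n$. The \emph{context} of a time $j$ is the factor $w[j-\ell,j+\ell]$.

Suppose that we are given a word and an exact orbit on each interval. Let $\cE$ be the set of $\zeta=(\zeta_H)\in\prod_H[-1,1]^2$, indexed by the handles, for which the equation
\begin{equation}\label{e.lin}
y_k=A_{k-1,k}\,y_{k-1}+b_k
\end{equation}
has a solution with $|y_k|\le1$ on all the intervals. Here $b_k=\sigma_\ell\zeta_H$ if $k\in H$, and $b_k=0$ otherwise. The set $\cE$ is a symmetric convex body containing a ball of radius $e^{-Cn}$.

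A collection of words, one on each interval, \emph{realizes} the scheme if:
\begin{enumerate}
\item the times in a handle have the same context, which is not a $q$-word and occurs at no other time;
\item the tiles in a class $T$ carry the same word $w_T$, which does not contain the context of any handle;
\item at most $J$ distinct factors of length $\sqrt n$ start at times outside the tiles;
\item there are exact orbits with $\vol\cE\le e^{-\gamma}$.
\end{enumerate}
Let $\cG_Q$ be the set of $(t,\xi)$ such that every scheme of degree $Q$ and size $n\ge\epsilon_0\lambda$ satisfies
\begin{equation}\label{e.good}
\sum_{\text{realizations}}\ \prod_T\frac{e^{-e(w_T)}}{\max(1,Z_{|w_T|})}\le e^{C_1J-\gamma+n/Q}.
\end{equation}

\begin{proposition}\label{p.prob}
There is $Q_0$ such that, for each $Q\ge Q_0$ and $\varepsilon$ small, the complement of $\cG_Q$ has normalized measure at most $\varepsilon^{c(Q)}$, with $c(Q)>0$.
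\end{proposition}

\begin{proof}
Fix $t$, a scheme, the contexts of the handles, and all the $\xi_v$ except those of these contexts. The remaining variables form a point $\xi'$ of a cube.

We first fix the words as well, and bound the probability of (4). Consider the system whose state consists of $\xi'$ and one point for each interval. It iterates all the intervals simultaneously and keeps $\xi'$ fixed. Its dimension is at most $4Q$. Its maps are made of $g_t$ and translations, so they are bounded in every $C^k$. By (H2) and (Y1) with $k$ large, its orbits are covered by $e^{n/(4Q)}$ charts $\psi$. Differentiating an orbit along a unit vector in a chart gives a solution of \eqref{e.lin} with $|y_k|\le1$. So the derivative of $\xi'\circ\psi$ maps the unit ball into $\cE$. Take $\rho=e^{-Cn}$ such that $\cE$ contains the ball of radius $\rho$. At a point where $\vol\cE\le e^{-\gamma}$, the singular values then satisfy $\prod\max(\rho,\varsigma_i)\le Ce^{-\gamma}$. Sorting them dyadically and applying (Y2), we find that (4) has probability at most $e^{-\gamma+n/(2Q)}$.

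Next we count the words. Given the $w_T$, there are at most $e^{C_1J+o(n)}$ ways to fill in the rest. Indeed, read the times outside the tiles from left to right. If the factor of length $\sqrt n$ starting at the current time has already started at an earlier such time, point to that occurrence and advance by $\sqrt n$. Otherwise write one symbol. This uses $O(\sqrt n)$ pointers and $J+O(\sqrt n)$ symbols.

By (2), the weights $e^{-e(w_T)}$ do not depend on $\xi'$. Neither does their sum $Z'_m\le Z_m$ over the words of length $m$ which avoid the chosen contexts. There are at most $e^{Cn/Q^2}$ choices of these contexts. Hence the left side of \eqref{e.good} has expectation at most $e^{C_1J-\gamma+3n/(4Q)}$. Apply Markov's inequality and sum over the schemes and over $n$.
\end{proof}

\subsection{Turns}
Three times $i<p<j$ form a \emph{turn of level $s$} if each of the numbers $d(i,p)$, $d(p,j)$ and $d(i,p)+d(p,j)-d(i,j)$ is at least $s$.

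\begin{lemma}\label{l.covector}
For a turn of level $s$ there are covectors $\varphi_k$, $i\le k\le j$, such that
$$e^{-d(p,k)}\le|\varphi_k|\le
\begin{cases}e^{d(k,i)-d(p,i)}&\text{if }k\le p,\\ e^{d(k,j)-d(p,j)}&\text{if }k\ge p,\end{cases}$$
and $\big|\sum_{i<k\le j}\varphi_k\cdot b_k\big|\le4e^{-s}$ whenever \eqref{e.lin}, with arbitrary $b_k$, has a solution bounded by $1$.
\end{lemma}

\begin{proof}
Let $\varphi^-$ and $\varphi^+$ be the unit vectors most expanded by $A_{pi}$ and $A_{pj}$. A unit vector orthogonal to $\varphi^-$ has an image of norm $e^{-d(p,i)}$ at time $i$, and of norm at least $e^{d(p,j)}|\varphi^-\wedge\varphi^+|$ at time $j$. So $|\varphi^-\wedge\varphi^+|\le e^{-s}$, and we can choose signs with $|\varphi^+-\varphi^-|\le2e^{-s}$. Put $\varphi_k=A_{kp}^T\varphi^-$ for $k\le p$, and $\varphi_k=A_{kp}^T\varphi^+$ for $k>p$. Then $|\varphi_i|=e^{-d(p,i)}$ and $|\varphi_j|=e^{-d(p,j)}$, which gives the bounds on $|\varphi_k|$. The sum telescopes to $\varphi_j\cdot y_j-\varphi_i\cdot y_i+(\varphi^--\varphi^+)\cdot y_p$.
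\end{proof}

Every pass produces a turn of level about $\lambda/2$. The parameter $t$ allows us to exclude simple turns that are much deeper. Let $\cG_0$ be the set of $(t,\xi)$ for which no word has all of the following properties:
\begin{itemize}
\item it has length at most $4\lambda/c_1$ and a single pass;
\item it has at most $\lambda/(10C_1)$ distinct factors of length $\lambda^{1/3}$;
\item it has an exact orbit with a turn of level $1.4\lambda$ whose middle time is the pass.
\end{itemize}

\begin{proposition}\label{p.first}
For $\varepsilon$ small, the complement of $\cG_0$ has normalized measure at most $\varepsilon^{1/5}$.
\end{proposition}

\begin{proof}
By the counting argument above, there are at most $e^{0.1\lambda+o(\lambda)}$ such words. Fix one of them and fix $\xi$. By (H1), the covectors of Lemma \ref{l.covector} decay exponentially on both sides of the pass. As $\varepsilon\to0$, the orbit converges near the pass to that of $q$, and the covectors converge to the conormals of the tangency. So $\sum\varphi_k\cdot\partial_tg_t(z_{k-1})$ converges to the Melnikov series which expresses the speed of the unfolding. It is therefore bounded away from zero.

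Repeat the first part of the proof of Proposition \ref{p.prob}, with $t$ in place of $\xi'$. By Lemma \ref{l.covector}, the derivative of $t$ in each chart is $O(e^{-1.4\lambda})$ at the orbits in question. They occur for a set of $t$ of measure at most $e^{-1.4\lambda+o(\lambda)}$.
\end{proof}

\section{Walks on trees}\label{s.trees}

Let $x_0,\dots,x_N$ be a walk along the edges of a finite simplicial tree. The \emph{tips} are $x_0$, $x_N$ and the vertices $x_k$ with $x_{k-1}=x_{k+1}$. We assume that any two tips are at even distance. A vertex is \emph{special} if it is a tip, the midpoint of two tips, or of degree at least $3$.

\subsection{Folds}
Let $D(i,j)$ be the diameter of $\{x_i,\dots,x_j\}$. An interval $F=[i,j]$ is a \emph{fold of level $s$} if
$$D(i,j)=D(i+1,j)=D(i,j-1)=s,\qquad D(i+1,j-1)=s-1.$$
In a tree, the circumscribed ball of a finite set grows with the set, and a new vertex increases the diameter exactly when it lies outside this ball. So $D(i,j)-D(i,j-1)\in\{0,1\}$ is monotone in $i$, and it jumps exactly at the folds. Therefore:
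\begin{itemize}
\item[(F1)] A time is the right end, or the left end, of at most one fold. An interval $[a,b]$ contains $b-a-D(a,b)$ folds.
\end{itemize}
In a fold of level $s$, the vertices $x_{i+1},\dots,x_{j-1}$ lie within $(s-1)/2$ of their circumcenter $o$. The two ends lie at distance $(s+1)/2$ from $o$, in the same direction. The edge leaving or containing $o$ in this direction is the \emph{central} edge. Choose a time $p$, the \emph{peak}, such that $x_p$ is at distance $s$ from both ends; then $x_p$ is a tip. The \emph{magnitude} of a time $k\in F$ is the distance from $x_k$ to $x_i$ if $k\le p$, and to $x_j$ if $k\ge p$.

\begin{lemma}\label{l.nested}
Suppose that the geodesics from some $x_k$ to $x_0$ and to $x_N$ have lengths at least $2h$ and share $h$ edges. Then there are nested folds of all levels $s\le2h$ with a common peak.
\end{lemma}

\begin{proof}
Let $y$ be the end of the $h$ shared edges. Among the visited vertices on the same side of $y$ as $x_k$, let $x_p$ be farthest from $y$. Then $x_0$ and $x_N$ are at distance at least $2h$ from $x_p$. The geodesic from $x_p$ to any visited vertex within distance $2h$ follows $[x_p,y]$ for at least half of its length. So the diameter of a set of such vertices containing $x_p$ is its largest distance to $x_p$. Hence the smallest interval around $p$ with both ends at distance $s$ from $x_p$ is a fold.
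\end{proof}

We now attach a step of the walk to each fold. Fix an edge. Its crossings cut the walk into \emph{excursions}, alternately on its two sides. The \emph{height} of a vertex is its distance to the farther endpoint of the edge, and the height of an excursion is the largest height of its vertices. By the parity assumption, excursions on opposite sides have different heights.

For $h=1,2,\dots$ in turn, delete each excursion of height $h$ which has two neighbors, both higher. Merge these neighbors into one excursion, with the larger of their heights. When an excursion of height $h$ is deleted, extend it in both directions of time until the walk first reaches height $h$, respectively $h+1$, on the opposite side. The intervals obtained are folds of levels $2h-1$ and $2h$. We say that the first \emph{covers} the step \emph{entering} the excursion, and that the second covers the step \emph{leaving} it. A step of a fold $F$ is \emph{free in $F$} if no fold strictly contained in $F$ covers it.

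\begin{lemma}\label{l.ranks}
A fold of level $s$ has exactly $s+1$ free steps, all on the geodesics from the peak to the ends. They can be given the \emph{ranks} $1,\dots,s+1$ as follows. The step of rank $2\mu-1$ comes after the peak and takes the magnitude from $\mu$ to $\mu-1$. The step of rank $2\mu$ comes before the peak and takes it from $\mu-1$ to $\mu$. The fold covers its step of rank $s+1$, and no other.
\end{lemma}

\begin{proof}
We start with a remark. Suppose that the first and last excursions of an interval reach heights greater than $H$ within it, and that the intermediate excursions on one given side have heights at most $H$. Then the latter all disappear by stage $H$: while one of them remains, the lowest intermediate excursion is lower than its neighbors. The folds so produced lie in the interval and have level at most $2H$.

Consider an edge off the geodesics from $o$ to the ends. The heights on its side away from $o$ are at most some $H<s/2$, and both ends have height greater than $H$ on the other side. By the remark, none of its crossings is free.

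Now consider an edge meeting these geodesics, the central edge included. An end separated from the peak by this edge has some height $\mu$, and the other vertices of $(i,j)$ on that side have heights at most $\mu-1$. The peak has height $s-\mu+1$, and an end on the side of the peak has height greater than $\mu$. Apply the remark to $[i,p]$ and $[p,j]$ with $H=\mu-1$. The one exception is the central edge when $s=2h$. There $\mu=h+1$ and the peak has height $h$, so the parity assumption allows $H=h-1$. In each of the two intervals, one crossing remains if the edge separates the peak from the corresponding end, and none otherwise.

A fold inside $F$ covering a remaining crossing must come from deleting the excursion of the peak. This requires height at least $s-\mu+1$ on the opposite side, so the edge is central. For the central edge, this excursion has height $h=\lceil s/2\rceil$ and is indeed deleted, by parity. If $s=2h-1$, then $F$ covers the entering step, of rank $2h$. If $s=2h$, then the entering step is covered by a smaller fold, and $F$ covers the leaving step, of rank $2h+1$.
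\end{proof}

\begin{lemma}\label{l.mono}
A step has a given rank in at most one fold. If it is free in two folds $F\subsetneq F'$, then its rank is larger in $F'$.
\end{lemma}

\begin{proof}
If the rank is $2\mu-1$, the right end of the fold is the first later time at height $\mu$ on the forward side of the step. So (F1) applies. Even ranks are symmetric.

Let $h^+$ and $h^-$ be the largest heights reached in a fold on the forward and backward sides of a free step. By Lemma \ref{l.ranks}, its rank is $\min(2h^+-1,2h^-)$, increased by $1$ if the fold covers it. A step free in $F'$ is not covered by $F$. So its rank does not decrease from $F$ to $F'$, and it cannot stay the same.
\end{proof}

A \emph{segment} is a part of the walk without special vertices; it is a geodesic. For consecutive edges of a segment, the excursions correspond to each other, the heights change by one, and no comparison between heights changes. Therefore:
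\begin{itemize}
\item[(F2)] If a fold covers a step of a segment as an entering (leaving) step, then all later (earlier) steps of the segment are covered in the same way, by folds contained in it.
\end{itemize}

\subsection{Peeling}
Suppose that some segments without common steps are given, partitioned into classes. A class $T$ has $m_T\le L$ members, and the shortest has $b_T$ steps. It has two \emph{handles}: the set of initial times and the set of final times of its members.

The \emph{letters} are the pairs $a=(T,y)$ with $1\le y\le b_T$, and we put $m_a=m_T$. In each member of $T$, the \emph{left step} of $a$ is the $y$-th step, and its \emph{right step} is the $(b_T-y+1)$-th step from the end. The left step comes no later than the right one; two steps are needed only because the members may have different lengths. A letter \emph{occurs} in a fold containing one of its steps. It is \emph{covered} by a fold which covers one of its left steps as a leaving step, or one of its right steps as an entering step. A fold covers at most one letter.

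A family $\cF$ of folds is \emph{closed} if it contains all folds contained in its members. For a handle $H$, let $\mu_H(\cF)$ be the largest magnitude of a time of $H$ in a fold of $\cF$, or $0$ if there is none. A \emph{move} replaces a closed family $\cF$ by a smaller one $\cF'$. It is \emph{productive} if there are a handle $H$ and a fold $F\in\cF$ such that:
\begin{itemize}
\item $\mu_H(\cF')<\mu_H(\cF)$;
\item the magnitude $\mu_H(\cF)$ is attained in $F$ at exactly one time of $H$, whose vertex lies on the geodesic from the peak to the corresponding end.
\end{itemize}

A letter is \emph{exposed} in $\cF$ if it occurs in $\cF$ and every fold of $\cF$ covering it is maximal in $\cF$. By (F2), its steps are then free in all folds of $\cF$ containing them. Its \emph{rank} in a fold is the largest rank of its steps there. This rank is carried by a left step if it is odd, and by a right step if it is even. Indeed, if a left step has even rank, the segment continues towards the peak, so the right step has an even rank at least as large. The other case is symmetric.

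\begin{lemma}\label{l.move}
Let $a=(T,y)$ be exposed in $\cF$, and let $\rho$ be its largest rank in $\cF$. There are at most $m_a$ folds in which $a$ has rank $\rho$. They are maximal, and removing them is a productive move, with $\mu_H(\cF)\ge\rho/2$.
\end{lemma}

\begin{proof}
The first two claims follow from Lemma \ref{l.mono}. Suppose that $\rho=2\mu-1$, and let $H$ be the handle of initial times of $T$. In a removed fold, exactly one left step has rank $\rho$, and it lies on the geodesic from the peak to the right end. So does the beginning of its segment, which has no special vertex. The magnitude there is $\mu+y-1$.

Consider any left step of $a$, in any fold of $\cF$, which does not have rank $\rho$ in that fold. Its rank is smaller, so it starts at magnitude at most $\mu-1$. The beginning of its segment then has magnitude at most $\mu+y-2$. The same bound holds if the fold ends before the left step is completed. Hence the move is productive. The case of even $\rho$ is symmetric, using the final times.
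\end{proof}

\begin{proposition}\label{p.peel}
\emph{(a)} There is a sequence of moves through closed families $\cF_1\supset\dots\supset\cF_{L+1}=\cF_*$, where $\cF_1$ consists of all folds, such that every letter occurring in $\cF_*$ is covered by $\cF_*$, and
$$\sum_{k=1}^L\gamma_k\ \ge\ \#(\cF_1\setminus\cF_*)+\sum_{a\text{ not occurring in }\cF_*}(\widetilde m_a-m_a)^+.$$
Here $\gamma_k$ is the number of productive moves from $\cF_k$ to $\cF_*$, and $\widetilde m_a$ is the number of $k\le L$ such that $a$ occurs in $\cF_k$.

\emph{(b)} From any closed family there is a sequence of moves in which the number of productive moves is at least the number of letters covered by the family.
\end{proposition}

\begin{proof}
Stage $k$ starts from $\cF_k$. As long as there is an exposed letter with $m_a\le k$, choose one whose largest rank is greatest, call it the \emph{pivot}, and apply Lemma \ref{l.move}. Let $\cF_{k+1}$ be the family which remains. Every letter with $m_a\le k$ occurring in $\cF_{k+1}$ is covered by $\cF_{k+1}$.

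We claim that a letter $a$ with $m_a\le k$ which ceases to be covered during a move of stage $k$ is the pivot of that move. All folds covering $a$ are removed, so they are maximal and $a$ is exposed. Let $F$ be one of them, of level $s$. The rank of $a$ in $F$ is $s+1$. By the choice of the pivot, the pivot has rank at least $s+1$ in $F$. By Lemma \ref{l.ranks}, $F$ covers the pivot, which is therefore $a$.

Consequently, a letter with $\widetilde m_a>m_a$ which does not occur in $\cF_*$ is a pivot during stage $\widetilde m_a$. A move of stage $k$ with pivot $a$ is counted $k=m_a+(k-m_a)$ times in $\sum\gamma_k$, and it removes at most $m_a$ folds. This proves (a).

For (b), proceed as in stage $L$, and remove one maximal fold whenever no letter is exposed. Such a removal uncovers no letter. By the claim, every covered letter becomes a pivot before the family is empty.
\end{proof}

\section{Proof of the counting estimate}\label{s.ind}

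\subsection{The inductive statements}
The function $\log\det$ is submodular on sums of positive definite matrices. Hence, for $j-i\ge2$,
$$\nu(i,j):=R(i+1,j)+R(i,j-1)-R(i,j)-R(i+1,j-1)\ge0,$$
and $R(a,b)=\sum_{i=a}^{b-1}R(i,i+1)-\sum_{a\le i,\,j\le b}\nu(i,j)$. In particular, the total mass of $\nu$ on $[0,n]$ is $O(n)$, and
\begin{equation}\label{e.cut}
R(0,k)+R(k,n)-R(0,n)=\sum_{i<k<j}\nu(i,j).
\end{equation}
For an orbit of length $n$, put
$$B=\sum_{i,j}\nu(i,j)\min\Big(\frac{16(j-i)}n,\ \beta\Big).$$
Fix $c_0>0$ so small that
\begin{equation}\label{e.c0}
c_0<\frac1{50C_1},\qquad\frac\kappa2\,\theta^{\,2-1/(5C_1c_0)}>C_1.
\end{equation}
We prove the following two statements by induction on $n\ge n_*$.
\begin{itemize}
\item[(I$_n$)] $\sum_{|w|=n}\sup e^{-\theta R(0,n)+\kappa n+B}\le e^{-\sqrt n}$, where the supremum is over the orbits of $w$.
\item[(II$_n$)] Suppose that an orbit of a word of length $n$ has a turn $(0,p,n)$ of level $s\ge\max(1.5\lambda,\kappa n/2)$. Then the word has at least $c_0s$ distinct factors of length $\sqrt n$.
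\end{itemize}
Statement (I$_n$) implies $Z_n\le1$. By Propositions \ref{p.prob} and \ref{p.first}, Theorem \ref{t.B} is thus reduced to the next result.

\begin{proposition}\label{p.ind}
There are $n_*$ and $Q_1$ such that, for $\varepsilon$ small and $(t,\xi)\in\cG_0\cap\bigcap_{Q_0\le Q\le Q_1}\cG_Q$, statements \emph{(I$_n$)} and \emph{(II$_n$)} hold for all $n\ge n_*$.
\end{proposition}

The inductive step is proved by compactness. A \emph{test sequence} is a sequence of data $(\varepsilon,t,\xi,n,w,z)$, where $z$ is an orbit of a word $w$ of length $n\ge\epsilon_0\lambda$, such that:
\begin{itemize}
\item $\varepsilon\to0$;
\item $(t,\xi)$ belongs to $\cG_0$, and eventually to each $\cG_Q$ with $Q\ge Q_0$;
\item (I) and (II) hold for all lengths in $[n_*,n)$.
\end{itemize}
We pass to subsequences freely, and we assume that $\lambda/n\to\lambda_*\geq0$.

The functions $d(\tau n,\tau'n)/n$ converge to a pseudo-metric on $[0,1]$ satisfying the four-point condition. It defines a Lipschitz path in a real tree. Let $\len$ and $\diam$ be the length and diameter of this path, and put $\Delta=\len-\diam$. By (I),
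\begin{equation}\label{e.speed}
\theta\cdot(\text{diameter})\ge\kappa\cdot(\text{duration})\quad\text{for every subpath.}
\end{equation}
If $\lambda_*>0$, then by (H1) the path is a polygon whose vertices are the passes. The sides joining two passes have length at least $1.9\lambda_*$.

\subsection{A finite model}\label{ss.model}
Fix a test sequence and $\epsilon>0$. We construct a walk with segments as in Section \ref{s.trees}. The constants in $O(\cdot)$ do not depend on $\epsilon$.

\emph{Multiplicities.} Pad $w$ on both sides with distinct new symbols. Let $m_\ell(j)$ be the number of times in $[0,n]$ with the same context of radius $\ell$ as $j$. Then $P(\ell)=\sum_j1/m_\ell(j)$ is the number of distinct contexts, and it increases with $\ell$. Choose $\ell\ge\sqrt n$ with $\ell=o(n)$ and
$$\lim P(\ell)/n=\lim_{\alpha\to0}\lim P(\alpha n)/n,$$
and write $m=m_\ell$. By the pigeonhole principle there is an integer $L$, bounded in terms of $\epsilon$, such that at most $\epsilon n/2$ times have $L<m(j)\le2L/\epsilon$. Put
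$$\eta=\epsilon/L.$$
Then the times with $m(j)>L$ have at most $\eta n$ distinct contexts.

Call $j$ \emph{stable} if $m_{\alpha n}(j)=m(j)\le L$. An unstable time with $m(j)\le L$ contributes at least $L^{-2}$ to $P(\alpha n)-P(\ell)$. We fix $\alpha>0$ so small that there are at most $\eta n$ such times.

\emph{The polygon.} Choose finitely many \emph{sample times} in $[0,1]$ such that the inscribed polygon has length at least $\len-\eta/L$. They include $0$, $1$, the passes if $\lambda_*>0$, and any finitely many times we wish to prescribe. Let $G$ be the closed set of times at which the path is on the current side of the polygon and has not yet gone further along that side. On each complementary interval the path returns to its starting point. So these intervals carry length at most $\eta/L$, and by \eqref{e.speed} their total measure is $O(\eta/L)$.

Call \emph{special} the sample points, the midpoints of pairs of them, and the branch points of their convex hull.

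\emph{Tiles.} A time $j$ is \emph{good} if it is stable, its context is a factor of $w$ and not a $q$-word, and all times with this context are within distance $1$ of $nG$. There are only $O(\ell)$ contexts which are $q$-words. So all but $O(\eta n)$ of the times with $m(j)\le L$ are good.

Cut $[0,n]$ into intervals of length $\alpha'n$, with $\alpha'<\alpha/(2L)$. If two good times are at distance at most $\alpha'n$, stability shows that the sets of occurrences of their contexts are translates of each other. In each interval, consider the good times which are the first occurrence of their context, and take the smallest subinterval containing them. This subinterval and its translates to the other occurrences form a class of tiles. They carry the same word, and every good time lies in a tile.

The tiles are disjoint. Indeed, if two of them overlap, an endpoint of one lies in the other. Passing to first occurrences, we see that they are in the same class. But two occurrences of a stable context at distance at most $\alpha'n$ would force a periodicity giving more than $L$ occurrences.

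The left endpoints of a class form a handle, and so do the right endpoints. Once the classes reduced to points are discarded, conditions (1) and (2) in the definition of a realization hold.

In the limit, each tile determines a piece of the polygon. Discard a class if, for one of its tiles, this piece is a point, meets a special point, or contains a sample time. Tiles of the first kind lie in intervals where the path returns to its starting point, so their total duration is $O(\eta/L)$. The number of the others is bounded independently of $\alpha'$. Thus for $\alpha'$ small we discard only $O(\eta n)$ times, and:
\begin{equation}\label{e.junk}
\text{at most }O(\eta n)\text{ distinct factors of length }\sqrt n\text{ start outside the tiles.}
\end{equation}
We also take $\alpha'$ smaller than $\eta$ divided by the number of sample times. When $\lambda_*>0$, we take it so small that the tiles do not overlap the sojourns in the limit. This is possible because the contexts inside a sojourn are $q$-words.

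\emph{The unit.} Mark the special points and the endpoints of the tiles in the convex hull of the sample points. By Dirichlet's approximation theorem, there are arbitrarily small $u>0$ and subdivisions of the arcs between marked points such that all distances between vertices are within $\eta u$ of $u$ times their simplicial distances. The polygon becomes a walk, and its vertices are visited at times of $G$. The midpoints of tips are vertices, so the parity assumption holds, and the tiles become segments. By (F1),
\begin{equation}\label{e.total}
u\cdot\#\{\text{folds}\}=\Delta+O(\eta).
\end{equation}
The diameter of the path on a fold exceeds that of the walk by $O(\eta)$. So, by \eqref{e.speed}, a fold of level $s$ with $us\gg\eta$ gives a turn of level $(us-O(\eta))n$ which satisfies the condition on the length in (II).

For a letter $a$ of a class $T$, put $e_a=\lim e(w_T)/(nb_T)$. By (I), $e_a\ge0$. The diameter of the path on a tile is at most its length there, and these lengths exceed those of the polygon by at most $\eta$ in total. Taking $u$ small, we obtain
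\begin{equation}\label{e.letters}
\sum_a(e_a-\theta u)^+=O(\eta),\qquad\sum_T\Big(\kappa\frac{|w_T|}n-\theta ub_T\Big)^+=O(\eta).
\end{equation}
For a family of folds, let $e(\cF)$ be the sum of $e_a$ over the letters occurring in it.

\begin{lemma}\label{l.register}
Let $\cF$ be a closed family from which there is a sequence of moves, $\gamma$ of them productive.
\begin{itemize}
\item[(i)] We have $u\gamma\le e(\cF)+O(\eta)$.
\item[(ii)] If $w$ has at most $J_0n$ distinct factors of length $\sqrt n$, then $u\gamma\le C_1J_0+O(\eta)$. The same bound holds for $u\mu_H(\cF)$, if $H$ is the handle of a productive move from $\cF$.
\item[(iii)] The word $w$ realizes a scheme of bounded degree, with the single interval $[0,n]$, all the tiles, $J=O(\eta n)$, and $\vol\cE\le e^{-(u\gamma-O(\eta))n}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii), take as intervals the components of the union of the folds of $\cF$, enlarged by $\ell$. For (iii), take $[0,n]$. On each interval, use the exact orbit of Lemma \ref{l.exact}.

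The ends and the peak of a fold $F$ of level $s$ form a turn of level $(s-O(\eta))un$. Multiply the covectors of Lemma \ref{l.covector} by $e^{sun}$, and consider the linear form
$$\Theta_F(\zeta)=\sum_H\sum_{k\in H\cap F}\varphi_k\cdot\zeta_H.$$
Since $\sigma_\ell=e^{-o(n)}$, we have $|\Theta_F|\le e^{O(\eta)un}$ on $\cE$. At a time of magnitude $\mu$, we have $|\varphi_k|\le e^{(\mu+O(\eta))un}$. The reverse inequality holds, with the same error, on the geodesics from the peak to the ends.

Let $\Pi(\cF)$ be the polydisk $\{|\zeta_H|\le e^{-\mu_H(\cF)un}\text{ for all }H\}$. Consider a productive move $\cF\to\cF'$ with handle $H$ and fold $F$. We have $|\Theta_F|\le e^{O(\eta)un}$ on $\cE+\Pi(\cF)$. In the coefficient of $\zeta_H$, one term dominates all the others by a factor $e^{(1-O(\eta))un}$. So there is $v\in\Pi(\cF')$ with $\Theta_F(v)\ge e^{(1-O(\eta))un}$. Among the translates of $\cE+\Pi(\cF)$ by the segment $[0,v]$, we can then find $e^{(1-O(\eta))un}$ disjoint ones. All of them lie in $2(\cE+\Pi(\cF'))$. Thus
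$$\vol(\cE+\Pi(\cF))\le e^{-(1-O(\eta))un}\vol(\cE+\Pi(\cF')).$$
Other moves can only increase $\Pi$. As $u\gamma=O(1)$, we get $\vol\cE\le e^{-(u\gamma-O(\eta))n}$. The form $\Theta_F$ alone also gives $\vol\cE\le e^{-(u\mu_H(\cF)-O(\eta))n}$. Together with \eqref{e.junk}, this proves (iii).

For (i), keep the tiles that lie entirely in the union of the folds. Each component contains a sample time, so the tiles only partly included have total length $O(\eta n)$. We obtain a realized scheme with $J=O(\eta n)$. Apply \eqref{e.good} with $Q$ large and use $Z_{|w_T|}\le1$. For (ii), apply \eqref{e.good} to the scheme without tiles.
\end{proof}

\subsection{Deep turns are not simple}

\begin{lemma}\label{l.II}
No test sequence consists of counterexamples to \emph{(II$_n$)}.
\end{lemma}

\begin{proof}
Suppose otherwise, and let $s/n\to s_0>0$. Prescribe the limit of $p/n$ as a sample time. Lemma \ref{l.nested} gives nested folds $F_\tau$ with a common peak, of level $\tau/u$, for all $\tau\le s_0-O(\eta)$.

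Suppose first that $s<4\lambda$, so that $1.5\lambda_*\le s_0\le4\lambda_*$. The fold $F_{1.45\lambda_*}$ is too small to contain two passes. Its peak is a tip, hence a pass. Its word has at most $5c_0\lambda$ distinct factors of length $\lambda^{1/3}$. By Lemma \ref{l.exact} and \eqref{e.c0}, this contradicts $(t,\xi)\in\cG_0$.

Now suppose that $s\ge4\lambda$. Let $X(\tau)$ be $u$ times the number of letters occurring in $F_\tau$. Let $\cF(\tau)$ be the family of folds contained in $F_\tau$. Put $h=2C_1c_0s_0$, and let $\tau+h\le0.9s_0$.

Every letter occurring in $F_\tau$ is covered by $\cF(\tau+h)$. Otherwise it would be exposed in that family, with a step of magnitude at least $h/u$ in $F_{\tau+h}$. Lemmas \ref{l.move} and \ref{l.register}(ii) would then give $h\le C_1c_0s_0+O(\eta)$, which is false for small $\epsilon$. By Proposition \ref{p.peel}(b), Lemma \ref{l.register} and \eqref{e.letters}, it follows that
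$$X(\tau)\le\theta X(\tau+h)+O(\eta),\qquad X(\tau)\le C_1c_0s_0+O(\eta).$$
On the other hand, (II) applies to the shorter word of $F_{s_0/2}$. It therefore has at least $(c_0s_0/2-O(\eta))n$ distinct factors of length $\sqrt n$. By \eqref{e.junk} and \eqref{e.letters},
$$X(s_0/2)\ge\kappa c_0s_0/2-O(\eta).$$
The first inequality can be iterated at least $1/(5C_1c_0)-2$ times before the second is used. For small $\epsilon$, this contradicts \eqref{e.c0}.
\end{proof}

\subsection{Orbits with a long cancellation}
Put $\tau_0=\beta/24$. Call an orbit of length $n$ \emph{folded} if $\sum_{j-i>\tau_0n}\nu(i,j)>\sqrt n/100$.

\begin{lemma}\label{l.I}
Consider a test sequence of folded orbits for which \emph{(II$_n$)} also holds. Along a subsequence, $w$ realizes a scheme of some fixed degree $Q\ge Q_0$, with the single interval $[0,n]$, such that
\begin{equation}\label{e.margin}
\theta R(0,n)-\kappa n-B\ \ge\ \sum_Te(w_T)+C_1J-\gamma+2n/Q.
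\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: $\Delta>0$ and $\limsup B/n\le\beta\Delta$.} An interval longer than $\tau_0n$ contains in its interior a block $[a,b]$ of a grid of mesh $\tau_0n/4$. So for some block,
$$R(0,b)+R(a,n)-R(0,n)-R(a,b)=\sum_{i<a,\ j>b}\nu(i,j)\ge c\sqrt n.$$
Suppose that $\Delta=0$. Then the limit path is a geodesic, and it is injective by \eqref{e.speed}. The $d$-diameters of $[0,b]$ and $[a,n]$ are attained at pairs $(i,j)$ and $(i',j')$ within $o(n)$ of the endpoints. The four-point inequality gives $d(i,j)+d(i',j')\le d(i,j')+d(i',j)+C$. Hence the quantity above is $O(\log n)$, a contradiction.

For any $\alpha>0$, the intervals shorter than $\alpha n$ contribute $O(\alpha n)$ to $B$. The others contain a point of a grid of mesh $\alpha n/2$ in their interior, so their total $\nu$-mass is at most $\Delta n+o(n)$. This proves the bound on $B$.

\emph{Step 2: the folds that remain.} Apply Proposition \ref{p.peel}(a) to the finite model. Let $X$ be $u$ times the number of letters occurring in $\cF_*$, and put $\Delta_*=u\#\cF_*$. All these letters are covered by $\cF_*$. Proposition \ref{p.peel}(b), Lemma \ref{l.register}(i) and \eqref{e.letters} give $X\le\theta X+O(\eta)$, so $X=O(\eta)$. By \eqref{e.junk} and \eqref{e.letters}, each fold of $\cF_*$ then carries only $O(\eta n)$ distinct factors. By (II), its level $s$ satisfies
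$$us\le1.5\lambda_*+O(\eta).$$
We claim that
\begin{equation}\label{e.credit}
\sum_am_ae_a\le\theta\len-\kappa-(\theta+2\beta)\Delta_*+o(1),
\end{equation}
where $o(1)$ denotes a quantity which can be made arbitrarily small by the choice of the model. The left side is at most the sum, over all tiles, of $\theta\cdot(\text{length})-\kappa\cdot(\text{duration})$. By \eqref{e.speed}, this expression is non-negative on every interval.

If $\lambda_*=0$, it suffices to show that $\Delta_*=o(1)$. Prescribe $N_1$ sample times whose polygon has length at least $\len-\epsilon_1$. By (F1), the folds not containing one of these times in their interior contribute at most $\epsilon_1+O(\eta)$ to $\Delta_*$. The folds of level at most $s$ containing a given time in their interior all lie in an interval of diameter at most $2s$. By (F1) again, there are at most $2s$ of them. So $\Delta_*\le\epsilon_1+O(N_1\eta)$. Choose $\epsilon_1$ small, and then $\epsilon$.

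If $\lambda_*>0$, each fold of $\cF_*$ contains exactly one pass, which is its peak. Each pass carries at most one such fold of each level. Its contribution to $\Delta_*$ is therefore at most $1.5\lambda_*+O(\eta)$, and at most the length of the path on either side of it, up to $O(\eta)$. By (H1), the contribution is at most $0.8$ times the total length of its two sojourns, up to $O(\eta)$. This holds also when a sojourn is cut off by an end of the word. The sojourns do not overlap the tiles. On them, $\theta\cdot(\text{length})-\kappa\cdot(\text{duration})$ is at least $(\theta-\kappa/c_1)\cdot(\text{length})$. So \eqref{e.credit} follows from \eqref{e.const}.

\emph{Step 3: summation over the stages.} Put $E_1=\sum_ae_a$, and $E_k=e(\cF_k)$ for $2\le k\le L$. A letter is counted at most $m_a+(\widetilde m_a-m_a)^+$ times in $\sum E_k$. Recall that $L\eta=\epsilon$ and $X=O(\eta)$. Proposition \ref{p.peel}(a), \eqref{e.total} and \eqref{e.letters} give
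$$\sum_{k=1}^L(E_k-u\gamma_k)\le\sum_am_ae_a-(\Delta-\Delta_*)+O(\epsilon).$$
By Lemma \ref{l.register}(i), each term with $k\ge2$ is at least $-O(\eta)$. Using \eqref{e.credit} and $\theta+2\beta\le1$, we obtain
\begin{align*}
E_1-u\gamma_1&\le\theta\len-\kappa-(\theta+2\beta)\Delta+o(1)\\
&=\theta\diam-\kappa-2\beta\Delta+o(1).
\end{align*}
Take the scheme of Lemma \ref{l.register}(iii), with $\gamma_1$ productive moves. By Step 1, for a sufficiently fine model, \eqref{e.margin} holds with $\beta\Delta n/2$ in place of $2n/Q$. It remains to take $Q$ large.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{p.ind}]
Suppose first that $n\le\epsilon_0\lambda$. Then (II$_n$) is empty. For a word staying in the rectangles, (H1) shows that \eqref{e.cut} is $O(\log n)$ for every $k$. Summing over $k$ gives $B=O(\log n)$, and we apply (H3). Any other word is a $q$-word with at most one pass. For it, the same argument on each side of the pass gives $B\le\beta R(0,n)+O(\log n)$. Moreover, $R(0,n)\ge c_1n/2-C$, and $(\theta-\beta)c_1/2>\kappa$ by \eqref{e.const}. So (I$_n$) holds for $n_*\le n\le\epsilon_0\lambda$, if $n_*$ is large.

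Now let $n>\epsilon_0\lambda$, and assume (I) and (II) for smaller lengths. If $Q_1$ is large and $\varepsilon$ is small, then (II$_n$) holds, and the word of every folded orbit of length $n$ realizes a scheme of some degree $Q\in[Q_0,Q_1]$ satisfying \eqref{e.margin}. Indeed, otherwise we could let $Q_1\to\infty$ and $\varepsilon\to0$ and obtain a test sequence contradicting Lemma \ref{l.II} or Lemma \ref{l.I}. By \eqref{e.good}, the folded orbits attached to one scheme contribute at most $e^{-n/Q}$ to (I$_n$). There are polynomially many schemes, so all folded orbits contribute at most $\frac12e^{-\sqrt n}$.

For an orbit which is not folded, choose $k$ uniformly in $[n/3,2n/3]$. Let $B'$ and $B''$ be the values of $B$ on $[0,k]$ and $[k,n]$. An interval of length $\tau n$ with $\tau\le\tau_0$ has weight $16\tau$ in $B$. It is cut by $k$ with probability at most $4\tau$. If it is not cut, it has weight at least $24\tau$ in $B'$ or $B''$. We have $24\tau(1-4\tau)\ge16\tau+4\tau$, and the longer intervals have total mass at most $\sqrt n/100$. By \eqref{e.cut}, some $k$ satisfies
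$$-\theta R(0,n)+B\le-\theta R(0,k)+B'-\theta R(k,n)+B''+\sqrt n/100.$$
By induction, these orbits contribute at most
$$e^{\sqrt n/100}\sum_{n/3\le k\le2n/3}e^{-\sqrt k-\sqrt{n-k}}\le\tfrac12e^{-\sqrt n}.$$
This proves (I$_n$). The proofs of Theorems \ref{t.B} and \ref{t.A} are complete.
\end{proof}

\end{document}
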